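# Limit Theorems for the Cross-Match Test in Fixed and Growing Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the detection threshold and the limiting power of Rosenbaum's cross-match test. Existing power calculations for graph-based two-sample tests need the graph to depend locally on the data, a property that is not available for the minimum-distance matching. We avoid locality altogether. In every separable metric space, and along every path of alternatives that is differentiable in quadratic mean, the threshold is $N^{-1/4}$ and the limiting power depends on the path only through its Fisher information. For Gaussian location alternatives we then let the dimension $d$ vary arbitrarily with the sample size $N$. We prove that its only effect is to multiply the noncentrality parameter by $\sqrt{1-N^{-2/d}}$. We also obtain a central limit theorem with explicit mean and variance under smooth fixed alternatives in dimensions up to three.

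*Keywords:* cross-match test, optimal matching, detection threshold, central limit theorem, high-dimensional data

## 1. Introduction

The cross-match test of Rosenbaum (2005) pools two samples and pairs the observations so that the total distance within pairs is minimal. It rejects equality of the two distributions when few pairs contain one observation from each sample. Its null distribution is known exactly and does not depend on the sampling distribution or on the dimension. To plan a study, or to compare the test with its competitors, one also needs its power.

Several results bear on this question. Arias-Castro and Pelletier (2016) prove consistency against fixed alternatives. Mukherjee et al. (2022) prove asymptotic normality under fixed alternatives, after centering at the conditional mean given the pooled sample. Bhattacharya (2019) shows that the test has no asymptotic power at distance $N^{-1/2}$ from the null. Bhattacharya (2020) develops a distribution theory for tests built on stabilizing graphs, and finds the exact detection threshold of nearest-neighbor tests. To our knowledge, neither the threshold nor the limiting power of the cross-match test has been determined in any dimension $d\ge2$.

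The obstacle is the matching itself. Stabilization asks that the edges at a point be determined by nearby observations, whereas moving one observation can alter an optimal matching along a long alternating path. When the dimension grows, even the partner of a typical point is far from it.

Our arguments use other properties. In a fixed space, every observation lies in exactly one pair, and this reduces the effect of the matching on the mean to a single nonnegative remainder. In growing dimension, each observation has fewer than $N$ possible partners, and we control the likelihood ratio uniformly over them.

The paper makes three contributions. First, it gives the threshold $N^{-1/4}$ and the limiting power function in every separable metric space (Theorem 3.2). Second, it gives the limiting power against Gaussian shifts for every sequence of dimensions (Theorem 4.1). Third, it gives a central limit theorem with explicit deterministic centering under smooth fixed alternatives for $d\le3$, and shows that the term it omits is not negligible for $d\ge4$ (Theorem 3.3). For fixed alternatives with $d\ge4$, our centering remains random.

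Section 2 defines the statistic. Section 3 treats general metric spaces, Section 4 treats growing dimension, and Section 5 concludes. All proofs are in the appendices.

**Notation.** We write $[N]=\{1,\dots,N\}$ and $x_+=\max(x,0)$. The Euclidean norm is $\|\cdot\|$. The standard normal distribution function is $\Phi$, and $z_\alpha=\Phi^{-1}(1-\alpha)$. Limits are taken as $N\to\infty$. Constants $c,C>0$ do not depend on $N$ and may change between lines.

## 2. Definition of the Cross-Match Statistic

Let $(\mathcal X,\operatorname{dist})$ be a separable metric space. We observe $m$ draws from $P$ and $n$ draws from $Q$, all independent, with $N=m+n$ even. Put $p=m/N$ and $q=n/N$. Throughout, $p$ converges to a limit in $(0,1)$.

List the pooled sample in uniformly random order as $Z=(Z_1,\dots,Z_N)$. Set $W_i=1$ if $Z_i$ came from $Q$, and $W_i=0$ otherwise.

Fix $\gamma>0$. Let $M$ be the perfect matching of $[N]$ that minimizes $\sum_{ij\in M}\operatorname{dist}(Z_i,Z_j)^\gamma$, with ties broken by a fixed ordering of the matchings. The partner of $i$ is $M(i)$.

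**Definition 2.1** (Cross-match statistic). Let
$$
A_N=\sum_{ij\in M}1\{W_i\ne W_j\},\qquad T_N=\frac{pqN-A_N}{pq\sqrt{2N}}.
$$

The test rejects for large $T_N$. Under $P=Q$ the statistic is asymptotically standard normal, so the exact level-$\alpha$ critical value tends to $z_\alpha$. With $U_i=W_i-q$, the constraint $\sum_iU_i=0$ gives
$$
pqN-A_N=2\sum_{ij\in M}U_iU_j.\tag{2.1}
$$

We describe an alternative through
$$
R=pP+qQ,\qquad h=q\,\frac{dQ}{dR},\qquad \delta=h-q,\qquad v=h(1-h).
$$
Then $\int\delta\,dR=0$ and $\int v\,dR=pq-\int\delta^2dR$.

**Definition 2.2** (Within-pair variation). For $g:\mathcal X\to\mathbb R$, let
$$
D_N(g)=\sum_{ij\in M}\{g(Z_i)-g(Z_j)\}^2,
$$
and put $D_N=D_N(h)=D_N(\delta)$.

**Remark 2.1.** We also use the *mixture model*, with probability $\mathbb P^*$ and expectation $\mathbb E^*$. In it the $Z_i$ are i.i.d. with law $R$, and given $Z$ the labels are independent with $W_i\sim\text{Bernoulli}(h(Z_i))$. Conditioning on $\sum_iW_i=n$ recovers the two-sample model. Random labeling of this kind was used by Henze and Penrose (1999) for the multivariate runs test.

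## 3. Limit Theorems in Metric Spaces

### 3.1. A central limit theorem for general alternatives

The first result shows that the matching affects the limit law only through $D_N$. Define
$$
\sigma_N^2=\int(2v^2+4v\delta^2)\,dR+\operatorname{Var}_R(\delta^2)-\frac1{pq}\Big(\int(2v\delta+\delta^3)\,dR\Big)^2.
$$

**Theorem 3.1.** *Let $\mathcal X$, $P$ and $Q$ depend on $N$. Suppose that $\liminf\int v\,dR>0$ and $\mathbb E^*D_N=o(N)$. Then $\liminf\sigma_N>0$ and, in the two-sample model,*
$$
\frac{A_N-D_N-N\int v\,dR}{\sigma_N\sqrt N}\xrightarrow{d}\mathcal N(0,1).\tag{3.1}
$$

In a fixed space, $D_N$ can be controlled without smoothness or moment conditions.

**Lemma 3.1.** *Let $\mathcal X$ be fixed, and let $R=R_N$ converge in total variation. Suppose that for every $\eta>0$ some bounded Lipschitz function $g$ satisfies $\limsup\int(g_N-g)^2dR_N\le\eta$. Then $\mathbb ED_N(g_N)=o(N)$ and $\mathbb E^*D_N(g_N)=o(N)$.*

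### 3.2. Detection threshold and limiting power

**Assumption 1.** The space $\mathcal X$ and the law $P$ are fixed. The laws $P$ and $Q=Q_N$ have densities $f$ and $f_N$ with respect to a common measure. There are positive numbers $\theta_N\to0$ and a function $g\in L^2(P)$ such that
$$
\int\Big(\frac{\sqrt{f_N}-\sqrt f}{\theta_N}-\frac12g\sqrt f\Big)^2\to0,\qquad \mathcal I:=\int g^2dP>0.
$$

This is differentiability in quadratic mean, and $\mathcal I$ is the Fisher information of the path.

**Theorem 3.2.** *Under Assumption 1, put*
$$
\lambda_N=pq\,\mathcal I\,\theta_N^2\sqrt{N/2}.
$$
*If $\lambda_N\to\lambda<\infty$, then $T_N\xrightarrow{d}\mathcal N(\lambda,1)$, and the power of the level-$\alpha$ test tends to $\Phi(\lambda-z_\alpha)$. If $\lambda_N\to\infty$, then $T_N/\lambda_N\to1$ in probability, and the power tends to one.*

Thus the power tends to $\alpha$ when $N^{1/4}\theta_N\to0$ and to one when $N^{1/4}\theta_N\to\infty$. The metric, the exponent $\gamma$ and the dimension do not enter the limit.

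### 3.3. Fixed alternatives

**Theorem 3.3.** *Let $\mathcal X$, $P$ and $Q$ be fixed, with $P$ and $Q$ not mutually singular. Put $h_0=dQ/d(P+Q)$.*

*(i) The convergence (3.1) holds.*

*(ii) Let $\mathcal X=\mathbb R^d$, and let $P$ and $Q$ have moments of all orders. If $h_0$ is Hölder continuous of order $\beta\in(d/4,1]$ on the support of $P+Q$, then*
$$
\frac{A_N-N\int v\,dR}{\sigma_N\sqrt N}\xrightarrow{d}\mathcal N(0,1).
$$

*(iii) Let $\mathcal X=\mathbb R^d$, and let $P+Q$ have bounded density and bounded support. Suppose that $h_0$ is continuously differentiable, with nonzero gradient, near some point of the support. Then $N^{1-2/d}/D_N=O_{\mathbb P}(1)$. In particular, $D_N$ is not $o_{\mathbb P}(\sqrt N)$ when $d\ge4$.*

### 3.4. Comparison with results in the literature

(1) For nearest-neighbor tests, Bhattacharya (2020) finds the threshold $N^{-1/4}$ for $d\le8$. For $d\ge9$ the threshold depends on the dimension and on the direction of the alternative. Theorem 3.2 shows that the cross-match test has no such transition.

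(2) Theorem 3.3(i) is close to the conditionally centered limit theorem of Mukherjee et al. (2022). Theorem 3.1 allows the alternative and the space to vary with $N$. It also resolves the conditional mean into an explicit part and $D_N$, which is what makes a power calculation possible.

(3) The consistency proof of Arias-Castro and Pelletier (2016) rests on most matched points being close. Lemma 3.1 turns that property into an $L^2$ statement, which can be applied to the score of a local alternative.

## 4. Application to Gaussian Location Models of Growing Dimension

When $d$ grows, Lemma 3.1 is unavailable, and $D_N$ can cancel most of the signal. The next theorem identifies the fraction that survives. Put
$$
\rho_N=\sqrt{1-N^{-2/d}}.
$$

**Assumption 2.** We have $m=n$, $P=\mathcal N(\mu,I_d)$ and $Q=\mathcal N(\mu+\Delta,I_d)$, where $d$, $\mu$ and $\Delta$ may depend on $N$. The distance is Euclidean and $\gamma\in\{1,2\}$. Moreover,
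$$
\lambda_N:=\|\Delta\|^2\rho_N\sqrt{N/32}\to\lambda\in[0,\infty).
$$

**Theorem 4.1.** *Under Assumption 2, $T_N\xrightarrow{d}\mathcal N(\lambda,1)$. The power of the level-$\alpha$ test tends to $\Phi(\lambda-z_\alpha)$.*

No relation between $d$ and $N$ is required. The theorem covers three regimes.

- If $d=o(\log N)$, the power is the same as in fixed dimension.
- If $d\sim c\log N$, the noncentrality is multiplied by $\sqrt{1-e^{-2/c}}$.
- If $d/\log N\to\infty$, then $\lambda_N\sim\frac14\|\Delta\|^2\sqrt{N\log N/d}$.

**Remark 4.1.** In the last regime, nontrivial power occurs at $\|\Delta\|^2\asymp\sqrt{d/(N\log N)}$. This is smaller by a factor $\sqrt{\log N}$ than the scale that Reddi et al. (2015) find for the linear-time kernel test.

The proof has two ingredients. The first describes the matching under the null.

**Lemma 4.1.** *Let $d\to\infty$, let $\gamma\in\{1,2\}$, and let the $Z_i$ be i.i.d. $\mathcal N(0,I_d)$. Put $c_{ij}=Z_i\cdot Z_j/(d\rho_N)$. For every $r\ge1$,*
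$$
\frac1N\,\mathbb E\sum_{i=1}^N|c_{iM(i)}-1|^r\to0.
$$

The second transfers this information to the alternative. Write $s_i=2W_i-1$ and $s_I=\prod_{i\in I}s_i$ for $I\subset[N]$. Let
$$
K_r=\sum s_{e_1}\cdots s_{e_r},
$$
where the sum is over ordered $r$-tuples of distinct pairs of $M$.

**Lemma 4.2.** *Under Assumption 2 with $d\to\infty$, we have $n^{-r/2}\,\mathbb EK_r\to\lambda^r$ for every $r\ge1$.*

## 5. Conclusion

The local power of the cross-match test can be computed without knowing whether the optimal matching is local. In a fixed metric space the threshold is $N^{-1/4}$, and the Fisher information determines the power. For Gaussian shifts, dimension enters through the single factor $\sqrt{1-N^{-2/d}}$. Two questions are not resolved here: whether $D_N$ concentrates on the scale $o(\sqrt N)$ under fixed alternatives in dimension $d\ge4$, and how Theorem 4.1 extends beyond the Gaussian location model.

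# Appendices

## A. Auxiliary Lemmas

**Lemma A.1.** *(i) If $B,B'\subset\mathcal X$ have diameter at most $u$, then at most one pair of $M$ of length greater than $u$ has one end in $B$ and the other in $B'$.*

*(ii) If a sample in $\mathbb R^d$ has diameter at most $L$, then at most $C_d(L/u)^d$ pairs of $M$ are longer than $u$.*

*Proof.* Two pairs as in (i) cost more than $2u^\gamma$. Pairing their ends within $B$ and within $B'$ costs at most $2u^\gamma$, which contradicts optimality.

For (ii), assume $u\le L$ and cover the sample by $O((L/u)^d)$ grid cubes of diameter $u$. Each cube is within distance $2u$ of $O(1)$ others. By (i), $O((L/u)^d)$ pairs have length in $(u,2u]$. Sum over dyadic scales. $\square$

Let $(\phi_\alpha)$ be the orthonormal Hermite basis for standard Gaussian measure. For $f=\sum_\alpha f_\alpha\phi_\alpha$ on $(\mathbb R^d)^r$ and $\omega\ge2$, define
$$
\|f\|_{(\omega)}^2=\sum_\alpha\omega^{|\alpha|}f_\alpha^2.
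$$

**Lemma A.2.** *(i) We have $\|f\|_{L^\omega}\le\|f\|_{(\omega)}$.*

*(ii) There is a function $\kappa\ge0$ on $\mathbb R^d$, with Gaussian mean at most $2$, such that $f(y)^2\le\|f\|_{(2d)}^2\prod_{u=1}^r\kappa(y_u)$.*

*Proof.* The hypercontractive inequality of Nelson (1973) states that $\|f\|_{L^\omega}^2\le\sum_\alpha(\omega-1)^{|\alpha|}f_\alpha^2$. This gives (i).

For (ii), apply Cauchy–Schwarz with $\kappa(z)=\sum_{\alpha\in\mathbb N_0^d}(2d)^{-|\alpha|}\phi_\alpha(z)^2$. The mean of $\kappa$ is $(1-1/(2d))^{-d}\le2$. $\square$

**Lemma A.3.** *Let $s$ be uniform on the vectors in $\{-1,1\}^N$ with sum zero. Then $\mu_\ell:=\mathbb E[s_1\cdots s_\ell]$ satisfies $\mu_\ell^2\le\binom N\ell^{-1}$.*

*Proof.* Expand $\prod_i(1+xs_i)=(1-x^2)^{N/2}$. This gives $\mu_\ell=0$ for odd $\ell$, and $|\mu_\ell|=\binom{N/2}{\ell/2}/\binom N\ell$ for even $\ell$. Finally, $\binom{N/2}{\ell/2}^2\le\binom N\ell$. $\square$

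We set $\mu_\ell=0$ for $\ell>N$.

## B. Proofs for Section 3

**Proof of Theorem 3.1.** Define, in both models,
$$
S_N=N^{-1/2}\Big(2\sum_{ij\in M}U_iU_j+D_N-N\int\delta^2dR\Big).
$$
By (2.1), the left side of (3.1) equals $-S_N/\sigma_N$ in the two-sample model. Put
$$
\varphi_N(t,w)=\mathbb E^*\exp\Big(\mathrm itS_N+\mathrm iwN^{-1/2}\sum_iU_i\Big).
$$
Since $\sum_iU_i$ is an integer, Fourier inversion gives
$$
\mathbb Ee^{\mathrm itS_N}=\frac{\int_{|w|\le\pi\sqrt N}\varphi_N(t,w)\,dw}{\int_{|w|\le\pi\sqrt N}\varphi_N(0,w)\,dw}.\tag{B.1}
$$
This is Bartlett's device for conditional limit laws; see Holst (1979).

*Step 1: the limit of $\varphi_N$.* Write $\delta_i=\delta(Z_i)$, $v_i=v(Z_i)$ and $\varepsilon_i=U_i-\delta_i$. Under $\mathbb P^*$ and given $Z$, the $\varepsilon_i$ are independent and centered, with variances $v_i\le1/4$. For each pair,
$$
2U_iU_j+(\delta_i-\delta_j)^2=2\varepsilon_i\varepsilon_j+\sum_{l\in\{i,j\}}(2\varepsilon_l\delta_l+\delta_l^2)-2(\varepsilon_i-\varepsilon_j)(\delta_i-\delta_j).
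$$
The sum of the last terms over $M$ has conditional mean zero and conditional variance at most $2D_N$. It is therefore $o_{\mathbb P^*}(\sqrt N)$. Up to this error, $t\sqrt NS_N+w\sum_iU_i$ equals
$$
\sum_{ij\in M}\Big\{2t\varepsilon_i\varepsilon_j+\sum_{l\in\{i,j\}}(2t\delta_l+w)\varepsilon_l\Big\}+\sum_i\Big\{t\Big(\delta_i^2-\int\delta^2dR\Big)+w\delta_i\Big\}.
$$

Given $Z$, the first sum has independent, bounded, centered terms. Their total variance is
$$
4t^2\sum_{ij\in M}v_iv_j+\sum_i(2t\delta_i+w)^2v_i.
$$
Here $2\sum_{ij\in M}v_iv_j=\sum_iv_i^2-D_N(v)$, and $D_N(v)\le D_N$. By the law of large numbers, the variance divided by $N$ is
$$
\int\{2t^2v^2+(2t\delta+w)^2v\}\,dR+o_{\mathbb P^*}(1).
$$

The second sum is a function of $Z$ with i.i.d. bounded centered terms. Expand the conditional characteristic function of the first sum, and then the characteristic function of the second. This gives $\varphi_N(t,w)=e^{-V_N(t,w)/2}+o(1)$, where
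$$
V_N(t,w)=\int\{2t^2v^2+(2t\delta+w)^2v\}\,dR+\operatorname{Var}_R(t\delta^2+w\delta).
$$
The coefficient of $w^2$ is $pq$, and $\min_wV_N(t,w)=t^2\sigma_N^2$. In particular $\sigma_N^2\ge2\int v^2dR$, which is bounded away from zero.

*Step 2: domination.* Fix $t$ and let $|w|\le\pi\sqrt N$. In each pair, call $i$ an end with the larger value of $v$, and call the other end $j$. Condition on $Z$ and on all the labels $W_j$.

The coefficient of $W_i$ in the exponent is $x=(w+2tU_j)/\sqrt N$. For large $N$ we have $|x|\le4$, so
$$
|\mathbb E^*(e^{\mathrm ixW_i}\mid Z,W_j)|=\{1-2v_i(1-\cos x)\}^{1/2}\le e^{-v_ix^2/10}.
$$
Put $a=(|w|-2|t|)_+^2/(20N)$, which is at most $1$. Multiplying over the pairs,
$$
|\varphi_N(t,w)|\le\mathbb E^*e^{-a\sum_{i=1}^Nv_i}\le\exp\Big(-\tfrac12aN\int v\,dR\Big)\le e^{-c(|w|-2|t|)_+^2}.
$$

Along any subsequence on which the coefficients of $V_N$ converge, dominated convergence applies in (B.1). Completing the square in $w$ gives $\mathbb Ee^{\mathrm itS_N}=e^{-t^2\sigma_N^2/2}+o(1)$. The coefficients are bounded, so (3.1) follows. $\square$

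**Proof of Lemma 3.1.** Fix $\eta$, a corresponding $g$, and $u>0$. By separability, there are disjoint Borel sets $B_1,\dots,B_k$ of diameter at most $u$ whose union $B$ satisfies $\limsup R_N(B^c)\le u$. By Lemma A.1(i), at most $k^2$ pairs inside $B$ are longer than $u$. Also,
$$
D_N(g_N)\le2D_N(g)+4\sum_i(g_N-g)^2(Z_i).
$$
Each $Z_i$ has law $R_N$ in both models. In either model, therefore,
$$
\frac{\mathbb ED_N(g_N)}N\le\operatorname{Lip}(g)^2u^2+8\|g\|_\infty^2\Big(\frac{k^2}N+R_N(B^c)\Big)+4\int(g_N-g)^2dR_N.
$$
Let $N\to\infty$, then $u\to0$, then $\eta\to0$. $\square$

**Proof of Theorem 3.2.** Put $r_N=pf+qf_N$ and $g_N=\delta/(pq\theta_N)$. Since $\delta=pq(f_N-f)/r_N$,
$$
g_N\sqrt{r_N}=\frac{\sqrt{f_N}-\sqrt f}{\theta_N}\cdot\frac{\sqrt{f_N}+\sqrt f}{\sqrt{r_N}}.
$$
The last factor is bounded by $p^{-1/2}+q^{-1/2}$ and tends to $2$ in $P$-probability. Hence $g_N\sqrt{r_N}\to g\sqrt f$ in $L^2$. Also $\sqrt{r_N}\to\sqrt f$ in $L^2$. For every bounded measurable $\tilde g$, it follows that
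$$
\int(g_N-\tilde g)^2dR_N\to\int(g-\tilde g)^2dP.
$$

Taking $\tilde g=0$ gives $\int\delta^2dR=p^2q^2\theta_N^2(\mathcal I+o(1))$. Bounded Lipschitz functions are dense in $L^2(P)$, so Lemma 3.1 shows that $D_N$ has mean $o(N\theta_N^2)$ in both models. Since $|\delta|\le1$ and $\int\delta^2dR\to0$, we have $\sigma_N^2=2p^2q^2+o(1)$.

Theorem 3.1 now gives variables $G_N\xrightarrow{d}\mathcal N(0,1)$ such that
$$
T_N=G_N+\frac{N\int\delta^2dR-D_N}{pq\sqrt{2N}}=G_N+\lambda_N(1+o_{\mathbb P}(1)).
$$
Both assertions follow. $\square$

**Proof of Theorem 3.3.** We have $h=\Psi_N(h_0)$, where $\Psi_N(x)=qx/\{p(1-x)+qx\}$. These maps converge uniformly on $[0,1]$. Their derivatives are bounded above and away from zero.

(i) Lemma 3.1 applies to $g_N=h$. The limit of $\int v\,dR$ is positive because $P$ and $Q$ are not mutually singular. Apply Theorem 3.1.

(ii) Let $L$ be the diameter of the sample. By Lemma A.1(ii),
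$$
D_N\le C\int_0^Lu^{2\beta-1}\min\{N,(L/u)^d\}\,du\le CL^{2\beta}(N^{1-2\beta/d}+\log N).
$$
The moment condition gives $L=O_{\mathbb P}(N^\eta)$ for every $\eta>0$. Since $\beta>d/4$, we get $D_N=o_{\mathbb P}(\sqrt N)$.

(iii) Choose a ball $B$ of positive mass such that, on a slightly larger ball, one partial derivative of $h$ is bounded away from zero uniformly in $N$. With probability tending to one, $B$ contains at least $4cN$ observations.

Put $u=N^{-1/d}$. By Lemma A.1(ii), there is a constant $K$ such that at most $cN$ observations lie in pairs longer than $Ku$. For $x\in B$ and large $N$, the set
$$
\{z:\|z-x\|\le Ku,\ |h(z)-h(x)|\le\eta u\}
$$
has volume at most $CK^{d-1}\eta/N$. By Markov's inequality, except with probability $O(\eta)$, at most $cN$ observations in $B$ have another observation in their set.

Each of the remaining observations in $B$, of which there are at least $2cN$, lies in a pair contributing at least $\eta^2u^2$ to $D_N$. Thus $D_N\ge c\eta^2N^{1-2/d}$ with probability at least $1-O(\eta)-o(1)$. $\square$

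## C. Proofs for Section 4

Write $\rho=\rho_N$ and $\omega=\min(2d,\log N)$. Since $1-e^{-x}\ge\min(x,1)/2$,
$$
d\rho^2\ge\omega/4.\tag{C.1}
$$
In particular, $d\rho^2\to\infty$ whenever $d\to\infty$. Constants in this appendix may depend on the moment order $r$.

**Proof of Lemma 4.1.** Let $\Gamma_{ij}$ be the cosine of the angle between $Z_i$ and $Z_j$. Given $Z_i$, these cosines are independent over $j\ne i$. Each has density $b_d(1-x^2)^{(d-3)/2}$, where $b_d\ge c\sqrt d$.

*Step 1: an upper bound for every matching.* We use the spherical cap bound $\mathbb P(|\Gamma_{ij}|\ge x)\le(1-x^2)^{(d-1)/2}$. For $y\ge1$, Bernoulli's inequality gives $1-y^2\rho^2\le(1-\rho^2)^{y^2}$. Hence
$$
\mathbb P\Big(\max_{j\ne i}|\Gamma_{ij}|\ge y\rho\Big)\le N^{1-y^2(d-1)/d}.\tag{C.2}
$$

Put $\nu_i=(\|Z_i\|^2-d)/(2d\rho)$. By (C.1), $\nu_i\to0$ in every $L^r$. Define
$$
x_{ij}=\frac1\rho\Big(1-\frac{\|Z_i-Z_j\|^2}{2d}\Big)=c_{ij}-\nu_i-\nu_j.
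$$

Let $M'$ be any perfect matching chosen from the data. Take $i$ uniform on $[N]$ and independent of $Z$, and put $j=M'(i)$. Then $j$ is also uniform and independent of $Z$. It follows from (C.2) that, in every $L^r$,
$$
x_{ij}\text{ is bounded},\qquad (x_{ij}-1)_+\to0,\qquad x_{ij}-c_{ij}\to0.\tag{C.3}
$$

*Step 2: a matching that attains the bound.* Fix $\eta\in(0,1/2)$, and join $i$ to $j$ if $\Gamma_{ij}\ge(1-2\eta)\rho$. Integrate the density over $[(1-2\eta)\rho,(1-\eta)\rho]$. The edge probability $\pi_N$ then satisfies
$$
\pi_N\ge c\eta\rho\sqrt d\,\{1-(1-\eta)^2\rho^2\}^{d/2}\ge c\eta\rho\sqrt d\,N^{-(1-\eta)^2}.
$$
Thus $N\pi_N\to\infty$.

Given that $ij$ is an edge, the degree of $i$ has the law of $1+\text{Bin}(N-2,\pi_N)$. Deleting all vertices of degree above $(1+\eta)N\pi_N$ therefore leaves $(1-o(1))N^2\pi_N/2$ edges in expectation.

By Vizing's theorem, the edges of a simple graph of maximum degree $k$ can be partitioned into $k+1$ matchings. So the graph contains a matching of expected size at least $(1-\eta-o(1))N/2$. Complete it arbitrarily, and let $\eta$ decrease to zero slowly enough. With (C.3), this gives perfect matchings $M'$ for which $x_{iM'(i)}\to1$ in every $L^r$.

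*Step 3: optimality.* The matching $M$ maximizes $\sum\psi(x_{ij})$. Here $\psi(x)=x$ if $\gamma=2$, and $\psi(x)=(1-\sqrt{1-\rho x})/\rho$ if $\gamma=1$. In both cases $\psi$ is increasing on $(-\infty,1/\rho]$, and
$$
|\psi(x)-\psi(1)|\le2\big(|x-1|+|x-1|^{1/2}\big),\qquad \psi(1)-\psi(1-\eta)\ge\eta/2\quad(0<\eta<1).
$$

Comparison with $M'$ gives $\mathbb E\psi(x_{iM(i)})\ge\psi(1)-o(1)$. By (C.3), $\mathbb E(\psi(x_{iM(i)})-\psi(1))_+\to0$. Hence $\mathbb E|\psi(x_{iM(i)})-\psi(1)|\to0$, and so $x_{iM(i)}\to1$ in probability. The moment bounds in (C.3) complete the proof. $\square$

**Proof of Lemma 4.2.**

*Step 1: a change of measure.* The matching depends only on distances. We may therefore take $Z_l\sim\mathcal N(s_l\theta,I_d)$, where $\theta$ is independent of $s$ and uniform on the sphere of radius $\|\Delta\|/2$. Then
$$
\lambda_N=\sqrt n\,\|\theta\|^2\rho.
$$
Let $\mathbb E_0$ denote expectation for i.i.d. standard Gaussian $Z_l$. For $I\subset[N]$ and bounded $f$, we have $\mathbb E[s_If(Z)]=\mathbb E_0[\Lambda_If(Z)]$, where
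$$
\Lambda_I=\mathbb E_{s,\theta}\Big[s_I\prod_{l=1}^Ne^{s_l\theta\cdot Z_l-\|\theta\|^2/2}\Big].
$$

We use the standard Hermite expansion of a Gaussian likelihood ratio; see, for example, Kunisky, Wein and Bandeira (2022). Write $e^{\theta\cdot z-\|\theta\|^2/2}=\sum_{k\ge0}H_k(\theta,z)$, where $H_k$ is the Hermite component of degree $k$. Then $H_0=1$, $H_1=\theta\cdot z$, and
$$
H_k(-\theta,z)=(-1)^kH_k(\theta,z),\qquad \mathbb E_0[H_k(\theta,Z_1)H_l(\theta',Z_1)]=1\{k=l\}\frac{(\theta\cdot\theta')^k}{k!}.\tag{C.4}
$$
Consequently,
$$
\Lambda_I=\sum_{k\in\mathbb N_0^N}\mu_{\ell(k)}\,\mathbb E_\theta\prod_lH_{k_l}(\theta,Z_l).\tag{C.5}
$$
Here $\ell(k)$ counts the even entries of $k$ inside $I$ together with the odd entries outside $I$. The term in which $k$ is the indicator of $I$ is
$$
G_I=\mathbb E_\theta\prod_{l\in I}\theta\cdot Z_l.
$$

Let $\mathbf i=(i_1,\dots,i_r)$ range over tuples of distinct indices, and apply $M$ coordinatewise. Then
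$$
\mathbb EK_r=2^{-r}\sum_{\mathbf i}\mathbb E_0\big[1\{\mathbf i\cap M(\mathbf i)=\emptyset\}\,\Lambda_{\mathbf i\cup M(\mathbf i)}\big].\tag{C.6}
$$

*Step 2: the leading term.* For $|I|=2r$, the moment formula for the sphere gives
$$
G_I=\frac{(\|\theta\|^2d\rho)^r}{d(d+2)\cdots(d+2r-2)}\sum_\Pi\prod_{kl\in\Pi}c_{kl},
$$
where $\Pi$ ranges over the perfect matchings of $I$.

Let $I$ consist of $r$ distinct pairs drawn uniformly from $M$, each randomly oriented. By Lemma 4.1 and Hölder's inequality, the product for $\Pi=M|_I$ has mean $1+o(1)$.

Every other $\Pi$ contains a factor $c_{kl}$ whose indices come from different pairs. Given $Z$, such a couple $(k,l)$ is uniform among the $N(N-2)$ ordered couples of distinct indices that are not partners. Therefore
$$
\mathbb E_0|c_{kl}|^r\le2\,\mathbb E_0|c_{12}|^r\le C(d\rho^2)^{-r/2}\to0.
$$
By Hölder's inequality, these other products have mean $o(1)$. So replacing $\Lambda$ by $G$ in (C.6) gives
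$$
(n\|\theta\|^2\rho)^r(1+o(1))=n^{r/2}(\lambda^r+o(1)).
$$
It remains to show that $\Lambda-G$ contributes $o(N^{r/2})$.

*Step 3: a bound that is uniform in the partners.* Fix $\mathbf i$, and let $V=[N]\setminus\mathbf i$. For $a,b\in\mathbb N_0^r$ and $k\in\mathbb N_0^V$, let $e$ be the number of even entries of $(a,b)$, and let $o$ be the number of odd entries of $k$. For $y\in(\mathbb R^d)^r$, define
$$
F(y)={\sum_{a,b,k}}'\mu_{e+o}\,\mathbb E_\theta\Big[\prod_{u=1}^rH_{a_u}(\theta,Z_{i_u})H_{b_u}(\theta,y_u)\prod_{l\in V}H_{k_l}(\theta,Z_l)\Big].
$$
The prime omits the term with $a=b=(1,\dots,1)$ and $k=0$. Step 4 shows that this series converges in the norms used below.

For a tuple $\mathbf j$ of $r$ distinct elements of $V$, let $F_{\mathbf i,\mathbf j}$ be the part of the sum in which $k$ vanishes on $\mathbf j$. This random function does not depend on $Z_{\mathbf j}$. By (C.5),
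$$
\Lambda_{\mathbf i\cup\mathbf j}-G_{\mathbf i\cup\mathbf j}=F_{\mathbf i,\mathbf j}(Z_{\mathbf j}).\tag{C.7}
$$

For $S\subset V$, let $F^S$ be the part of the sum in which $S\subset\operatorname{supp}k$. These are the iterated resampling differences of the decomposition in Efron and Stein (1981). Inclusion–exclusion gives $F_{\mathbf i,\mathbf j}=\sum_{S\subset\mathbf j}(-1)^{|S|}F^S$. By Cauchy–Schwarz and the orthogonality in (C.4),
$$
\mathbb E_0\max_{\mathbf j}\|F_{\mathbf i,\mathbf j}\|_{(\omega)}^2\le2^r\sum_{S\subset V}\mathbb E_0\|F^S\|_{(\omega)}^2=2^r\,\Xi.\tag{C.8}
$$
Here, with $\theta'$ an independent copy of $\theta$,
$$
\Xi={\sum_{a,b,k}}'\mu_{e+o}^2\,\omega^{|b|}\,2^{|\operatorname{supp}k|}\,\frac{\mathbb E(\theta\cdot\theta')^{|a|+|b|+|k|}}{a!\,b!\,k!}.
$$

*Step 4: $N^r\Xi\to0$.* Put $\tau=\|\theta\|^2/\sqrt d$. By (C.1),
$$
N\tau^2=\frac{2\lambda_N^2}{d\rho^2}\to0,\qquad \omega\tau^2\le\frac{8\lambda_N^2}N.\tag{C.9}
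$$
The odd moments of $\theta\cdot\theta'$ vanish. Its even moments are at most those of $\tau\xi$, where $\xi$ is standard normal. All coefficients in $\Xi$ are nonnegative, so we may replace $\theta\cdot\theta'$ by $\tau|\xi|$. We first bound the resulting power series at a point $x\ge0$.

Summing over the even values of one coordinate of $k$ gives $2\cosh x-1\le e^{x^2}$. Summing over its odd values gives $2\sinh x\le2xe^{x^2}$. For $o+e\le N$, Lemma A.3 and the inequality $w(N-w+1)\ge N$ for $1\le w\le N$ give
$$
\binom No\mu_{e+o}^2\le\prod_{w=o+1}^{o+e}\frac w{N-w+1}\le(o+2r)^{4r}N^{-e}\le C\,2^oN^{-e}.
$$
For fixed $(a,b)$, therefore,
$$
\sum_k\mu_{e+o}^2\,2^{|\operatorname{supp}k|}\frac{x^{|k|}}{k!}\le CN^{-e}\exp(Nx^2)\sum_{o=0}^N(4x)^o\le CN^{-e}\exp(65Nx^2).
$$
The last step uses $(4x)^o\le2^{-o}\max(1,8x)^N\le2^{-o}\exp(64Nx^2)$.

Next,
$$
\sum_{a,b}N^{-e}\omega^{|b|}\frac{x^{|a|+|b|}}{a!\,b!}=\Big(\sinh x+\frac{\cosh x}N\Big)^r\Big(\sinh\omega x+\frac{\cosh\omega x}N\Big)^r.
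$$
For large $N$ we have $r\omega^2\le N$. The terms of the series with $e=0$ and with $e\ge1$ then sum to at most
$$
C\omega^rx^{2r}\exp(66Nx^2)\qquad\text{and}\qquad CN^{-1}(\omega x+N^{-1})^{2r-1}\exp(66Nx^2),\tag{C.10}
$$
respectively.

Let $\tau_0=1/(20\sqrt N)$. Then $\tau/\tau_0\to0$ by (C.9), and $66N\tau_0^2<1/2$.

Every retained term with $e=0$ has degree at least $2r+1$. Its value at $x=\tau|\xi|$ is thus at most $(\tau/\tau_0)^{2r+1}$ times its value at $x=\tau_0|\xi|$. By (C.10) and (C.9), these terms contribute at most
$$
C(\tau/\tau_0)^{2r+1}\omega^r\tau_0^{2r}=C(\tau/\tau_0)(\omega\tau^2)^r\le C(\tau/\tau_0)N^{-r}.
$$
The terms with $e\ge1$ contribute at most
$$
CN^{-1}(\omega/\sqrt N)^{2r-1}\le CN^{-r-1/2}(\log N)^{2r}.
$$
Hence $N^r\Xi\to0$.

*Step 5: evaluation at the chosen partners.* Put
$$
Y_{\mathbf i,\mathbf j}=|F_{\mathbf i,\mathbf j}(Z_{\mathbf j})|\big/\|F_{\mathbf i,\mathbf j}\|_{(\omega)}.
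$$
We set this to zero if the denominator vanishes or if $\mathbf i$ and $\mathbf j$ intersect. We claim that
$$
\sum_{\mathbf i}\mathbb E_0Y_{\mathbf i,M(\mathbf i)}^2\le CN^r.\tag{C.11}
$$

If $\omega=\log N$, condition on the observations outside $\mathbf j$ and apply Lemma A.2(i). This gives $\mathbb E_0Y_{\mathbf i,\mathbf j}^\omega\le1$, and so
$$
\mathbb E_0\max_{\mathbf j}Y_{\mathbf i,\mathbf j}^2\le N^{2r/\omega}=\exp(2r).
$$

If $\omega=2d$, Lemma A.2(ii) gives $Y_{\mathbf i,\mathbf j}^2\le\prod_u\kappa(Z_{j_u})$. The map $\mathbf i\mapsto M(\mathbf i)$ permutes the tuples of distinct indices. The left side of (C.11) is therefore at most $(2N)^r$. This proves the claim.

By (C.7), (C.8), (C.11) and Cauchy–Schwarz, the contribution of $\Lambda-G$ to (C.6) is at most $CN^r\Xi^{1/2}=o(N^{r/2})$. $\square$

**Proof of Theorem 4.1.** By passing to subsequences, we may assume that $d$ is constant or that $d\to\infty$.

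Suppose that $d$ is constant. Then $\rho\to1$ and $\Delta\to0$. After a translation and a rotation, $P=\mathcal N(0,I_d)$ and $\Delta$ points along the first axis. Assumption 1 holds with $\theta_N=\|\Delta\|$, $g(z)=z_1$ and $\mathcal I=1$. Theorem 3.2 with $p=q=1/2$ gives the result. Along any subsequence with $\Delta=0$, use Theorem 3.1 instead.

Suppose that $d\to\infty$. By (2.1), $T_N=K_1/\sqrt n$. Since $s_e^2=1$ for every pair $e$,
$$
K_{r+1}=K_1K_r-r(n-r+1)K_{r-1},\qquad K_0=1.
$$
Thus $n^{-r/2}K_r$ is a monic polynomial of degree $r$ in $T_N$. Its coefficients converge to those of the Hermite polynomial $\mathrm{He}_r$.

A variable $G\sim\mathcal N(\lambda,1)$ satisfies $\mathbb E\,\mathrm{He}_r(G)=\lambda^r$. Lemma 4.2 and induction on $r$ now give $\mathbb ET_N^r\to\mathbb EG^r$ for every $r$. The normal law is determined by its moments, which proves the theorem. $\square$

## References

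Arias-Castro, E. and Pelletier, B. (2016). On the consistency of the crossmatch test. *Journal of Statistical Planning and Inference* 171, 184–190.

Bhattacharya, B. B. (2019). A general asymptotic framework for distribution-free graph-based two-sample tests. *Journal of the Royal Statistical Society, Series B* 81, 575–602.

Bhattacharya, B. B. (2020). Asymptotic distribution and detection thresholds for two-sample tests based on geometric graphs. *Annals of Statistics* 48, 2879–2903.

Efron, B. and Stein, C. (1981). The jackknife estimate of variance. *Annals of Statistics* 9, 586–596.

Henze, N. and Penrose, M. D. (1999). On the multivariate runs test. *Annals of Statistics* 27, 290–298.

Holst, L. (1979). Two conditional limit theorems with applications. *Annals of Statistics* 7, 551–557.

Kunisky, D., Wein, A. S. and Bandeira, A. S. (2022). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. In *Mathematical Analysis, its Applications and Computation*, Springer, 1–50.

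Mukherjee, S., Agarwal, D., Zhang, N. R. and Bhattacharya, B. B. (2022). Distribution-free multisample tests based on optimal matchings with applications to single cell genomics. *Journal of the American Statistical Association* 117, 627–638.

Nelson, E. (1973). The free Markoff field. *Journal of Functional Analysis* 12, 211–227.

Reddi, S., Ramdas, A., Póczos, B., Singh, A. and Wasserman, L. (2015). On the high dimensional power of a linear-time two sample test under mean-shift alternatives. *Proceedings of AISTATS*, 772–780.

Rosenbaum, P. R. (2005). An exact distribution-free test comparing two multivariate distributions based on adjacency. *Journal of the Royal Statistical Society, Series B* 67, 515–530.

Vizing, V. G. (1964). On an estimate of the chromatic class of a p-graph. *Diskretnyi Analiz* 3, 25–30.
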